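\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\tV}{\widetilde V}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The irreducibility of the Severi varieties of\\ del Pezzo surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a del Pezzo surface in characteristic $p\ge 11$. We show that the variety of integral curves on $X$ of any given class and any given positive geometric genus is empty or irreducible, and that its general member is nodal. The same holds for all $p$ if $K_X^2\ge4$, and for all odd $p$, with one surface excluded, if $K_X^2\ge2$. For $p=2$ and $K_X^2=1$ irreducibility can fail.
\end{abstract}

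\subsection*{Introduction}

Let $X$ be a del Pezzo surface over an algebraically closed field of characteristic $p>0$, with canonical class $K$. For $\beta\in{\rm Pic}(X)$, let $V_g(\beta)\subset|\beta|$ be the closure of the set of integral curves of geometric genus $g$. The Severi problem asks whether $V_g(\beta)$ is irreducible.

In characteristic zero the problem was solved for the plane by Harris \cite{Ha} and for Hirzebruch surfaces by Tyomkin \cite{Ty1}. Their deformation theory fails in characteristic $p$, where the general curve of given genus on a rational surface need not even be nodal \cite{Ty2}. Christ, He and Tyomkin \cite{CHT1,CHT2} used tropical geometry to settle the case of the plane in all characteristics and to treat further toric surfaces. Del Pezzo surfaces of degree at most five are not toric. For them the case $g=0$ is due to Testa \cite{Te} in characteristic zero. Beheshti, Lehmann, Riedl and Tanimoto \cite{BLRT} extended it, for $-K\cdot\beta\ge3$, to the surfaces satisfying the following hypothesis.
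\begin{itemize}
\item[(H)] Either $K^2\ge4$; or $K^2\in\{2,3\}$, $p\ge3$, and $X$ is not the double plane branched along the Klein quartic in characteristic three; or $K^2=1$ and $p\ge11$.
\end{itemize}

Our main result, Theorem \ref{main}, solves the Severi problem under the same hypothesis for every $\beta$ and every $g\ge1$. The surface is not assumed to be general. An example at the end of the paper shows that some restriction on $p$ is necessary; we do not claim that (H) is optimal.

The proof has two parts. In the first we show that each component of $V_g(\beta)$ contains a divisor of degenerate curves (Section \ref{lower}). Following the method of Caporaso and Harris \cite{CH}, which Bujokas \cite{Bu} adapted to an elliptic curve in a ruled surface, we force the curves to contain a smooth anticanonical curve. The limits may involve inseparable covers, and we do not describe their deformations. Instead we bound the number of moduli of nearby maps, and use the fact that the boundary of $\overline M_g$ is a divisor.

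In the second part we lower the genus, as in \cite{Ha}, and bring the resulting curves to a standard form which lies on only one component. In genus one this is done by sliding rational components along one another, a technique taken from \cite{Te} (Section \ref{one}). Two classes on surfaces of degree one need a separate treatment (Section \ref{small}). Higher genus is treated in Section \ref{end}. The genus zero theorem of \cite{BLRT} is an input throughout this part.

\section{Dimension Estimates and Strata}\label{dims}

This section does not use (H). The \emph{degree} of a class $\beta$ is $d=-K\cdot\beta$. The genus $g(C)$ of an integral curve is its geometric genus, and $p_a$ denotes arithmetic genus. We write $m_+=\max(m,0)$. We use the standard facts on del Pezzo surfaces \cite[III.3]{Ko}, and the smoothness of the general anticanonical curve \cite{KN}.

The stack $\overline{\mathcal M}_g(X,\beta)$ of stable maps is proper, and all its components have dimension at least $d+g-1$. A family of curves can be generically simultaneously normalized after a finite, possibly inseparable, base change. For these facts see \cite{AO} and \cite[\S2]{CHT1}. Such base changes do not affect dimensions and will be made without comment.

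\subsection{Contact with an Elliptic Curve}

Fix a smooth curve $E\in|-K|$. Let $f:\Gamma\to X$ be a morphism from a connected projective nodal curve whose image contains $E$. A \emph{floor} is a connected component of $f^{-1}(E)$ dominating $E$. Let $\Gamma_1,\dots,\Gamma_n$ be the components of $\Gamma$ which are neither contracted nor mapped into $E$, and let $\rho_i$ be the number of points of $\Gamma_i$ lying on floors.

\begin{lem}\label{genus}
We have
\[ p_a(\Gamma)\ge 1+\sum_i\bigl(g(\Gamma_i)+(\rho_i-1)_+\bigr). \]
Suppose that equality holds, that $f$ is stable and that all $\rho_i$ are positive. Then each floor is a smooth curve of genus one with contracted rational trees attached, the $\Gamma_i$ are smooth and disjoint, and $\Gamma$ has no other components.
\end{lem}
\begin{proof}
Each of the $t\ge1$ floors has arithmetic genus at least one. If $n'$ of the $\rho_i$ are positive, the incidence graph of the floors and these $\Gamma_i$ has first Betti number at least $\sum\rho_i-t-n'+1$. Adding the contributions gives the inequality. In case of equality the graph is connected and nothing else contributes to $p_a(\Gamma)$. Any remaining components would form contracted rational trees attached at one point, which stability excludes.
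\end{proof}

Let $P\subset E$ be a finite set. For an integral curve $C\ne E$, let $r(C)$ be the number of points of the normalization of $C$ lying over $E\setminus P$, and put
\[ \eps(C)=g(C)+(r(C)-1)_+ .\]

\begin{prop}\label{bound}
Let $W\subset|\beta|$ be an irreducible closed subset whose general member $C$ is integral and different from $E$. Then $\dim W\le\eps(C)$.
\end{prop}
\begin{proof}
We use induction on $d$. If $r=r(C)>0$, the images $x_1,\dots,x_r$ of the $r$ points satisfy a relation $\sum\mu_jx_j={\rm const}$ in ${\rm Pic}(E)$, with all $\mu_j>0$. They therefore depend on at most $r-1$ parameters. Fixing them and adding them to $P$, we reduce to the case $r=0$.

Suppose that $\dim W>0$. The general member of $W$ cuts a fixed divisor on $E$, so the members through a chosen point of $E\setminus P$ contain $E$. Let $Z$ be a component of this hyperplane section, let $D\in Z$ be general, and let $C_1,\dots,C_m$ be the components of $D$ other than $E$. Approach $D$ by an arc of general members of $W$. Let $F:S\to X$ be the stable reduction of the family of their normalizations, and let $f:\Gamma\to X$ be its special fibre.

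Every point of $f^{-1}(E\setminus P)$ lies on a floor. Otherwise some connected component $T$ of $f^{-1}(E)$ is mapped to a point outside $P$. The horizontal part of $F^*E$ is mapped into $P$, so $T$ is a connected component of the support of $F^*E$. It thus supports a non-zero vertical Cartier divisor having degree zero on each component of $T$. By Zariski's lemma $T$ is the whole fibre, which is absurd.

Hence a component $\Gamma_i$ lying over $C_j$ has $\rho_i\ge r(C_j)$, as well as $g(\Gamma_i)\ge g(C_j)$. By induction and Lemma \ref{genus},
\begin{equation}\label{chain}
\dim W-1=\dim Z\le\sum_j\eps(C_j)\le\sum_i\bigl(g(\Gamma_i)+(\rho_i-1)_+\bigr)\le g(C)-1 .
\end{equation}
\end{proof}

We call an irreducible component $V$ of some $V_g(\beta)$ a \emph{Severi component}. We write $\tV$ for the closure in $\overline{\mathcal M}_g(X,\beta)$ of the normalizations of its general members.

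\begin{cor}\label{dim}
Every component $V$ of $V_g(\beta)$ has dimension $d+g-1$. Restriction to $E$ maps it dominantly to the complete linear system of $\beta|_E$.
\end{cor}
\begin{proof}
This linear system has dimension $d-1$, and the fibres have dimension at most $g$ by Proposition \ref{bound}. On the other hand $\dim V=\dim\tV\ge d+g-1$.
\end{proof}

\subsection{Simple Maps}

A stable map is \emph{simple} if its image cycle is reduced and it contracts no subcurve of positive arithmetic genus. This is an open condition.

\begin{lem}\label{keep}
{\rm(a)} Every simple map lies in $\tV$ for some Severi component $V$.

{\rm(b)} Let $f\in\tV$ be simple, and let $\Sigma$ be a set of nodes of its source having distinct images in $X$. Then $f$ lies in an irreducible closed subset $Z\subset\tV$ whose general point has no contracted component, and has as its nodes exactly the deformations of the nodes in $\Sigma$. The images of its components vary independently and fill out Severi components $V_1,\dots,V_n$.
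\end{lem}
\begin{proof}
Consider the simple maps of a fixed combinatorial type. A \emph{junction} is either a node lying on no contracted component, or a maximal contracted tree. Let $r_j$ be the number of non-contracted branches at the $j$th junction, and let $d_i,g_i$ be the degrees and genera of the non-contracted components. Then
\[ g-1=\sum(g_i-1)+\sum(r_j-1). \]
The junctions lie over singular points of the image, and a contracted tree has at most $r_j-3$ moduli. By Corollary \ref{dim} these maps depend on at most
\[ \sum(d_i+g_i-1)+\sum(r_j-3)_+=d+g-1-\sum\min(r_j-1,2) \]
parameters. This proves (a).

For (b), let $Z$ be a component through $f$ of the locus in $\tV$ where the nodes in $\Sigma$ persist. Locally this locus is defined by $|\Sigma|$ equations, so $\dim Z\ge d+g-1-|\Sigma|$. The nodes in $\Sigma$ belong to different junctions. Comparing with the bound above, we see that at the general point of $Z$ there are exactly $|\Sigma|$ junctions, that all have $r_j=2$, and that the bound is attained.
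\end{proof}

We call $Z$ a \emph{stratum} of $V$ with \emph{pieces} $V_1,\dots,V_n$, and say that it is obtained by \emph{keeping} $\Sigma$. By properness we may specialize the pieces to arbitrary maps $f_i\in\tV_i$. The result is a point of $\tV$ obtained by gluing the $f_i$, possibly through contracted components. It is simple if the dual graph of the stratum is a tree and the $f_i$ are simple with no common image component.

\subsection{Nodal Curves}\label{branches}

Let $D\in|\beta|$ be nodal. The normal bundle of its normalization $\nu$ is $\omega\otimes\nu^*\mathcal O(-K)$, which has no first cohomology. The nodes of $D$ can therefore be smoothed independently. Thus the branches of $V_g(\beta)$ at $D$ are smooth, and correspond to the connected partial normalizations of $D$ of arithmetic genus $g$. We describe a branch by its \emph{glued} nodes, the ones which are not normalized.

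Each branch lies in a single Severi component. In particular, a stratum whose general image is nodal belongs to only one Severi component.

\section{Rational Curves and the Picard Lattice}

In this section we assume (H) and $K^2\le7$. We use the following consequences of \cite[Theorems 1.2 and 1.5]{BLRT}.

\begin{thm}\label{zero}
If $\beta$ is nef and big of degree at least three, then $V_0(\beta)$ is irreducible. In degree two, the normalization $f$ of the general member of each component of $V_0(\beta)$ is free, that is, $f^*T_X$ is globally generated.
\end{thm}

\subsection{Splitting off a Conic}

A \emph{conic} is a nef class $Q$ of degree two and square zero, or a member of the corresponding pencil. The pencil has $8-K^2$ singular members, each a pair of $(-1)$-curves meeting once. A nef class is either big or a multiple of a conic.

Put $\delta=9-K^2$. Given a presentation of $X$ as a blow-up of the plane, write $(a;b_1,b_2,\dots)$ for $a\ell-\sum b_ie_i$, with exponents denoting repetition. Put $A_j=(3;1^j)$. By \cite[Corollary 2.5]{Te}, every nef class is, for a suitable presentation, a sum of classes from the list
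\begin{equation}\label{gens}
\ell,\qquad Q_1=\ell-e_1,\qquad Q_2=\ell-e_2,\qquad A_j\quad(2\le j\le\delta).
\end{equation}
Every conic equals $Q_1$ for some presentation \cite[Lemma 2.15]{Te}. Both are statements about the lattice, valid in any characteristic.

If $K^2=1$ and $e$ is a $(-1)$-curve, we denote by $e'$ the $(-1)$-curve $-2K-e$. We have $e\cdot e'=3$.

\begin{lem}\label{lattice}
Let $\beta$ be nef and big of degree $d\ge3$, and not of the form $m\ell$ or $3A_8$. Then $\beta=Q+\gamma$, where $Q$ is a conic, $Q\cdot\gamma>0$, and
\begin{itemize}
\item if $d=3$, then $\gamma$ is a $(-1)$-curve and $Q\cdot\gamma<p$;
\item if $d=4$, then $\gamma$ is a conic;
\item if $d\ge5$, then $\gamma$ is nef and big.
\end{itemize}
If $d\ge5$ and $p_a(\beta)\ge2$, we may arrange that $\gamma\cdot a\ne1$ for some component $a$ of a singular member of $|Q|$.
\end{lem}
\begin{proof}
For $d\le4$, apart from $Q_1+Q_2$, the list (\ref{gens}) gives the following classes. The conic $Q$ is written first.
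\[
\begin{array}{r@{\;=\;}l@{\qquad}r@{\;=\;}l}
A_6&(1;1)+(2;0,1^5)& A_8+\ell&(2;1^4)+(2;0^4,1^4)\\
A_8+Q_1&(4;3,1^7)+e_1& A_8+A_6&(1;0^7,1)+(5;2^6,1)\\
A_8+A_7&(1;1)+(5;1,2^6,1)& 2A_8+Q_1&(4;2^3,1^4)+(3;1,0^2,1^4,2)\\
A_5&(1;1)+(2;0,1^4)& 2A_8+A_7&(1;0^7,1)+(8;3^7,1)\\
A_7+Q_1&(2;1^4)+(2;1,0^3,1^3)& 4A_8&(1;0^7,1)+(11;4^7,3)\\
2A_7&(1;1)+(5;1,2^6)
\end{array}
\]
The three classes of degree three have $Q\cdot\gamma=2,3,4$ respectively.

Let $d\ge5$. We first find a conic $Q$ with $\beta-Q$ nef. This is clear if $Q_1$, $Q_2$ or some $A_j$ with $j\le5$ is a summand of $\beta$. Otherwise $\beta$ has as a partial sum one of $2A_7$, $2A_8+A_7$, $4A_8$, or, for some $j\ge6$, one of
\[ A_j+\ell=(2;1^4)+(2;0^4,1^{j-4}),\qquad A_j+A_6=(3;2,1^5)+(3;0,1^{j-1}). \]
If $\beta-Q$ is not big, it equals $mQ'$ for a conic $Q'$ and some $m\ge2$, and we replace $Q$ by $Q'$.

Finally, suppose that $p_a(\beta)\ge2$ and $\gamma\cdot a=1$ for all $a$. Then $\beta=-K+mQ$ with $m\ge1$, and we may assume that $Q=Q_1$. The class
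\[ \beta-Q_2=(m-1)Q_1+(3;2,0,1^{\delta-2}) \]
has square $d-4>0$. It is nef: the last summand is nef if $\delta\le7$, while for $\delta=8$ it is a $(-1)$-curve meeting $Q_1$ and $m\ge2$. Since $\beta\cdot Q_2=m+2>2$, the conic $Q_2$ has the required property.
\end{proof}

\subsection{Nodality and Monodromy}

The nef and big classes of degree at most two are $A_8$, $A_7$ and $2A_8$. The system $|A_7|$ is pulled back from a double plane branched along a smooth quartic. Hence $V_0(A_7)$ is the dual curve of the quartic, and is irreducible. The system $|2A_8|$ defines a double cover $\varphi$ of a quadric cone, branched at the vertex and along a smooth sextic $B\subset\PP^3$ of genus four.

Recall that a curve of degree less than $p$ has the same generic orders of contact with hyperplanes as in characteristic zero \cite{SV}. In particular, such a plane curve, if it is not a line, is birational to its dual.

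\begin{prop}\label{nodal}
Let $\beta$ be nef and big of degree $d\ge2$. Then $V_0(\beta)$ is not empty, and the general member $C$ of each of its components is nodal. If $d\ge3$, then $C$ is transverse to any given reduced curve $D$.
\end{prop}
\begin{proof}
A free curve of degree two is immersed. This settles the class $A_7$. An immersed curve in $|2A_8|$ which is not nodal comes from a plane having contact of order at least four with $B$, and there are only finitely many such planes.

Let $d\ge3$. If $C$ is nodal with normalization $f$, then $f^*T_X$ is an extension of $\mathcal O(d-2)$ by $\mathcal O(2)$. Evaluation of the deformations of $f$ on any subscheme of length two of $\PP^1$ is therefore smooth. It follows that being tangent to $D$, passing through a singular point of $D$, and having a node on $D$ are conditions of positive codimension.

By Theorem \ref{zero} and Section \ref{branches}, it remains to find in $|\beta|$ a connected nodal curve with rational components. For $m\ell$ we take lines. Suppose that $\beta=Q+\gamma$ as in Lemma \ref{lattice}. If $d\ge5$ we use induction and the previous paragraph. If $d=3$ the pencil $|Q|$ is separable on $\gamma$. If $d=4$, the vertical tangent sheaves of the two pencils have the distinct classes $-K-2Q$ and $-K-2\gamma$. The induced map to $\PP^1\times\PP^1$ is thus generically \'etale, and general members are transverse.

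Finally, write $3A_8=(-K+e)+e'$. The system $|-K+e|$ is of type $A_7$ and has degree $4<p$ on $e'$. Its members not transverse to $e'$ are parametrized by finitely many rational curves, while $V_0(-K+e)$ has genus three. Hence $C+e'$ is nodal for general $C\in V_0(-K+e)$.
\end{proof}

\begin{lem}\label{mono}
Let $V$ be a Severi component of class $\beta$ and degree $d\ge2$ which contains a component of $V_0(\beta)$, and let $C\in V$ be general. As $E$ varies in $|-K|$, the monodromy group of $C\cap E$ is the symmetric group $S_d$.
\end{lem}
\begin{proof}
By Corollary \ref{dim}, the curve $C$ is transverse to a general $E$ and misses the base locus of $|-K|$. The incidence variety is thus a projective bundle over $C$, and the group is transitive. The group can only shrink when $C$ specializes to a curve transverse to a general $E$. We may therefore assume that $C$ is rational and $d\ge3$.

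There is a simple map of genus zero and class $\beta$ having a $(-1)$-curve $a$ as an end. Indeed, we can break the conic in Lemma \ref{lattice}, or use $\ell=Q_1+e_1$ or $3A_8=(-K+e)+e'$. By Theorem \ref{zero} and Lemma \ref{keep}, the curve $C$ specializes to $C'+a$, with $C'$ general in a component of $V_0(\beta-a)$. By induction the group contains $S_{d-1}$, and it is transitive.
\end{proof}

\subsection{Standard Curves}\label{standard}

Let $\beta$ be nef and big with $p_a(\beta)\ge1$. The $(-1)$-curves $a_1,\dots,a_t$ orthogonal to $\beta$ are disjoint. On the surface obtained by contracting them, the adjoint class $\beta'$ of $\beta$ is effective by Riemann--Roch and is non-negative on all $(-1)$-curves. It is therefore nef, and on $X$ we have
\[ \beta+K=\beta'+a_1+\dots+a_t,\qquad \beta'\cdot a_i=0 .\]

A \emph{standard curve} of class $\beta$ is a curve $E+C'+\sum a_i$, where $E\in|-K|$ is general and $C'$ has class $\beta'$. Here $C'$ is a general member of a component of $V_0(\beta')$ if $\beta'$ is big, and a possibly empty union of general conics otherwise. A standard curve is nodal unless $\beta=2A_8$. Normalizing it and gluing each rational component to $E$ at one point, we obtain a simple map of genus one, which we call a \emph{standard map}.

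\section{Lowering the Genus}\label{lower}

The next result does not use (H).

\begin{thm}\label{break}
Let $V$ be a component of $V_g(\beta)$, with $g\ge1$ and $d\ge3$. Then either $V$ contains a component of $V_{g-1}(\beta)$, or it has a stratum with two pieces glued at one node.
\end{thm}
\begin{proof}
It suffices to find a divisor in $V$ whose general member is not integral of genus $g$. Indeed, the reduced components of this member then satisfy $\sum g_i\le g$ and $\sum(d_i+g_i-1)\ge d+g-2$. As $d\ge3$, the member is either integral of genus $g-1$, or reduced with two components and $g_1+g_2=g$. In the second case Lemma \ref{keep} applies to its stable limit.

Suppose that $g=1$ and that there is no such divisor. The members of $V$ through $d-1$ general points then give a smooth family of genus one curves over a complete curve, with a section contracted in $X$. After a finite base change the family is a product and the section is constant. By the rigidity lemma all its fibres have the same image, a contradiction. From now on $g\ge2$.

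\medskip
{\bf Step 1.} \emph{A degenerate map.} Fix a smooth $E\in|-K|$, and let $P$ be a general divisor in the linear system of $\beta|_E$. Any $d-1$ of its points vary independently, and there are finitely many effective classes of degree less than $d$. So every integral curve $C\ne E$ of degree less than $d$ has $r(C)\ge1$.

By Corollary \ref{dim} there is a family $W\subset V$ of dimension $g$ cutting $P$ on $E$. Apply to $W$ the proof of Proposition \ref{bound}, and call the resulting map $f_0$. Equality holds throughout (\ref{chain}), so the second part of Lemma \ref{genus} applies. Moreover:
\begin{itemize}
\item over each $C_j$ with $\eps(C_j)>0$ lies exactly one $\Gamma_i$, and it has $g(\Gamma_i)=g(C_j)$ and $\rho_i=r(C_j)$;
\item the other $\Gamma_i$ are rational and have $\rho_i=1$;
\item the $C_j$ vary independently, in families of dimension $\eps(C_j)$.
\end{itemize}
Call \emph{principal} the genus one components of the floors and the $\Gamma_i$ of the first kind. Let $\Theta$ be the union of the $C_j$ with $\eps(C_j)=0$.

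If $r=r(C_j)\ge2$, the $r$ contact points of $C_j$ outside $P$ fill out a component of a divisor $\{\sum\mu_kx_k={\rm const}\}$ in $E^r$. Hence they all move, they are distinct, and they lie on no other $C_{j'}$. By stability the corresponding nodes join $\Gamma_i$ directly to genus one components of floors. We call these nodes \emph{mobile}.

Cutting the source at the mobile nodes leaves curves of compact type, the \emph{blocks}. The principal components of a block are either a single $\Gamma_i$ with $\rho_i\ge2$, or the genus one component of a floor together with some $\Gamma_i$ having $\rho_i=1$.

\medskip
{\bf Step 2.} \emph{A parameter space.} Let $H$ be very ample. Mark more than $3H\cdot\beta$ general points on each principal component, $n$ points in all. Let $\tV_n$ be the preimage of $\tV$ in $\overline{\mathcal M}_{g,n}(X,\beta)$. Recording the image cycle, the stabilized source and the images of the marked points, we map $\tV_n$ onto an irreducible projective variety
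\[ V^\sharp\subset|\beta|\times\overline M_{g,n}\times X^n \]
of dimension $d+g-1+n$. Let $y_0$ be the image of $f_0$.

Let $f_1$ be any map lying over $y_0$. Each principal component of $f_0$ survives stabilization, and so corresponds to a component of $f_1$. At most $H\cdot\beta$ of its marked points can have moved onto rational tails. On this component $f_0$ and $f_1$ therefore agree at more than $2H\cdot\beta$ points, and hence coincide. As the image cycles are equal, all other components of $f_1$ are contracted or mapped into $\Theta$. The images of the marked points and of the mobile nodes are not on $\Theta$, so by stability nothing is inserted at these points. Thus $f_1$ has the same principal components and mobile nodes as $f_0$, its blocks are as described above, and its other components form rational trees.

Since $f_0$ has a component of genus $1<g$, its source lies in the boundary of $\overline M_g$. Let $Y$ be a component through $y_0$ of the preimage of this boundary in $V^\sharp$. The boundary is $\mathbb Q$-Cartier, so
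\begin{equation}\label{dimY}
\dim Y=d+g-2+n .
\end{equation}
By properness, the generic point of $Y$ lifts to a map $f:\Gamma\to X$ specializing to some $f_1$ as above. Call a component of $\Gamma$ principal if its limit contains a principal component. The other components form unmarked rational trees.

\medskip
{\bf Step 3.} \emph{A principal component $\Gamma'$ of $\Gamma$ has the same genus as its image $C'$. If this genus is zero, then $C'$ has degree at least two.}

Let $\Gamma'_0$ be the limit of the normalization of $\Gamma'$, and let $I$ index the principal $\Gamma_i$ contained in it. Let $C'_0\to X$ be the stable limit of the normalization of $C'$. After inserting rational trees contracted in $X$, the curve $\Gamma'_0$ maps onto $C_0'$, compatibly with the maps to $X$.

If no component of $\Gamma'_0$ dominates $E$, then $\Gamma'_0$ lies in a block, and $g(\Gamma')=\sum_Ig(\Gamma_i)$. The images of these $\Gamma_i$ are distinct and have the same genera, so $g(C')\ge g(\Gamma')$. If the genus is zero, the limit of $C'$ contains a curve $C_j$ with $r(C_j)\ge2$, which has degree at least two.

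Otherwise, let $\rho_i'$ be the number of mobile nodes on $\Gamma_i$ which are nodes of $\Gamma'_0$. The description of the blocks gives
\[ g(\Gamma')=1+\sum_{i\in I}\bigl(g(\Gamma_i)+(\rho'_i-1)_+\bigr). \]
These $\rho_i'$ nodes have distinct images in $X$. So the image of $\Gamma_i$ in $C_0'$ meets the floors of $C_0'$ in at least $\rho_i'$ points. Lemma \ref{genus} applied to $C_0'$ again gives $g(C')\ge g(\Gamma')$. The opposite inequality always holds.

\medskip
{\bf Step 4.} \emph{Counting parameters.} Suppose that the $k$th principal component of $\Gamma$ has genus $h_k$ and covers a curve of degree $d_k$ with degree $m_k$. Its map to $X$ depends on at most $m_kd_k+h_k-1$ parameters. For $h_k=0$ this is the inequality $(d_k-1)+(2m_k-2)\le m_kd_k-1$, valid for $d_k\ge2$. For $h_k\ge1$ the cover is an isogeny or is purely inseparable, and has no moduli. In that case the bound is attained only if $m_k=1$.

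By a junction we now mean a node lying only on principal components, or a maximal non-principal tree meeting them in at least two points. Let $r_j$ be the number of principal branches at the $j$th junction. We claim that the points of attachment are determined, up to finitely many choices, by the image cycle and the maps on the principal components.

If the junction specializes to a mobile node, its two points form an isolated point of the fibre product of the two branches over $X$, by semicontinuity. Otherwise it specializes into a block. The adjacent principal components are then distinct, and all but at most one of them contain a principal $\Gamma_i$ in their limit. So their images are distinct. They also differ from the images of the non-principal components, whose limits lie in $\Theta$. Each point of attachment therefore lies over an intersection point of two different components of the image. This proves the claim.

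The non-principal part of the image cycle consists of rational curves. If its degree $d''$ is positive, it depends on at most $d''-1$ parameters. A junction contributes at most $(r_j-3)_+$ moduli to the stabilized source. Adding up as in Lemma \ref{keep}, we find
\[ \dim Y\le n+d+g-1-\sum_j\min(r_j-1,2)-\min(d'',1). \]
The stable model of $\Gamma$ is singular, so there is a junction. By (\ref{dimY}) there is exactly one, it has two branches, $d''=0$, and all our bounds are attained. There is thus one principal component, of genus $g-1$, or there are two, both of positive genus. Hence all $m_k$ equal one, and the image cycles form the required divisor in $V$.
\end{proof}

\section{Curves of Genus One}\label{one}

In this section and the next we assume (H) and $K^2\le7$. We fix a nef and big class $\beta$ of degree $d$, and make the inductive assumption that $V_g(\gamma)$ is empty or irreducible whenever $g\ge1$ and $\gamma$ has degree less than $d$.

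\begin{lem}\label{drop}
Let $V$ be a component of $V_g(\beta)$, with $g\ge1$ and $d\ge3$. Either $V$ contains a component of $V_{g-1}(\beta)$, or $g=1$ and $V$ has a stratum whose pieces are $|-K|$ and a component of $V_0(\beta+K)$.
\end{lem}
\begin{proof}
By Theorem \ref{break} we may assume that $V$ has a stratum with two pieces. Suppose that one of them, $V_1$, has genus $g_1\ge1$ and degree at least two. By Proposition \ref{nodal} its class contains a moving integral nodal curve of genus $g_1-1$. By the inductive assumption, $\tV_1$ contains the map obtained by gluing one node of this curve. Specialize the piece to this map and keep that node.

Otherwise, as $d\ge3$, there is only one piece of positive genus and it has degree one. It is then $|-K|$.
\end{proof}

\subsection{Splitting off a $(-1)$-curve}

\begin{lem}\label{leaf}
Suppose that $p_a(\beta)\ge2$, $d\ge3$ and $\beta\ne3A_8$. A component $V$ of $V_1(\beta)$ containing $V_0(\beta)$ has a stratum with pieces $V_1(\beta-a)$ and $a$, for some $(-1)$-curve $a$.
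\end{lem}
\begin{proof}
By Theorem \ref{zero}, $V$ contains every connected nodal curve in $|\beta|$ with rational components. If $\beta=m\ell$, take the union of $m-1$ lines, a conic $Q_1$ and $e_1$. It has a single node on $e_1$, which we keep.

Otherwise write $\beta=Q+\gamma$ as in Lemma \ref{lattice}. There is a nodal curve $D=C+a_1+a_2$, with $C$ integral and rational of class $\gamma$ and $a_1+a_2\in|Q|$, such that the numbers $n_i=C\cdot a_i$ are not both equal to one. For $d\ge5$ this follows from Proposition \ref{nodal}. For $d\le4$ we have $K^2\le2$ and $n_1+n_2=p_a(\beta)+1\ge3$, so only transversality has to be checked. If $d=4$ it holds because $n_i<p$: the class $-2K-\gamma$ is a conic when $K^2=2$, and $-4K-\gamma$ is a conic when $K^2=1$. If $d=3$, the pencil $|Q|$ has seven singular members, and its restriction to $C$ has at most six branch points.

Let $m\ge1$ be the number of branches of $V$ at a general point of $V_0(\beta)$. Each spanning tree of the dual graph of $D$ is a branch of $V_0(\beta)$. It can therefore be completed in exactly $m$ ways, by gluing one more node, to a branch of $V$.

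Suppose that every branch of $V$ at $D$ is a triangle, with one glued node between each two components. A triangle contains exactly one spanning tree with a given middle vertex. Counting the branches of $V$ by means of each of the three vertices, we obtain
\[ mn_1n_2=mn_1=mn_2 .\]
Since $n_1+n_2>0$, this forces $n_1=n_2=1$, a contradiction. So $V$ has a branch whose cycle is a loop at $C$, or a double edge between $C$ and one of the $a_i$. In this branch $a_1$ or $a_2$ is an end, and we keep its node.
\end{proof}

\subsection{Reduction to Standard Form}

A \emph{star} is a stratum of genus one whose pieces are $|-K|$ and some rational Severi components, the \emph{rays}, each glued to the anticanonical curve. If a simple map of genus one has a smooth anticanonical curve $E$ as a component, then keeping the nodes on $E$ gives a star.

\begin{lem}\label{slide}
Suppose that $\tV$ contains a simple map of genus one formed by a general $E\in|-K|$, a $(-1)$-curve $e$ glued to $E$, and general members $C_1,\dots,C_n$ of rational Severi components, glued to $E\cup e$ at distinct smooth points. Let $x\in C_1\cap(E\cup e)$. Then $\tV$ contains a simple map with the same image, in which $e$ is glued to $E$, the curve $C_1$ is glued to $E\cup e$ at $x$, and each other $C_i$ is glued to some point of $E\cup e$, possibly through contracted components.
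\end{lem}
\begin{proof}
Keep the nodes on the $C_i$. The curve $E\cup e$ deforms to a general member $A$ of $|-K+e|$. This system is free of base points, being the anticanonical system of a del Pezzo surface of degree at least two. So the pairs $(A,x)$, with $x$ a point of the normalization of $C_1$ lying over $A$, form an irreducible variety. We may therefore specialize the pair to $(E+e,x)$.
\end{proof}

\begin{prop}\label{genusone}
If $p_a(\beta)\ge2$ and $\beta\ne2A_8,3A_8$, then $V_1(\beta)$ is irreducible.
\end{prop}
\begin{proof}
We use the notation of Section \ref{standard}. If $\beta'$ is big, it is different from $A_8$ and $2A_8$, so $V_0(\beta')$ is irreducible. By Lemma \ref{mono} the standard maps form an irreducible family. This is also true when $C'$ is a union of conics, since these are determined by their points of attachment on $E$. Standard curves are nodal, so it suffices to show that, for every component $V$ of $V_1(\beta)$, the standard maps form a stratum of $V$.

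A star with pairwise disjoint rays is this stratum. Indeed, its rays add up to $\beta+K$. The $(-1)$-curves among them are thus exactly those on which $\beta+K$ is negative, namely the $a_i$. The others are nef and mutually orthogonal, so they consist of one big class or of copies of one conic.

By Lemmas \ref{drop} and \ref{leaf} we may assume that $V$ has a stratum with pieces $V_1(\beta-a)$ and $a$. Specialize the first piece to a standard map of class $\beta-a$. Its image does not contain $a$, since $(\beta-a)\cdot a>0$. If $a$ is glued to one of the $(-1)$-curves $e$ of this standard map, use Lemma \ref{slide} to move it to $E$. The other components remain on $E$, being disjoint from $e$. Keeping the nodes on $E$, we obtain a star with the following property:
\begin{itemize}
\item[($*$)] At most one ray is neither a $(-1)$-curve nor a conic. If such a ray has degree one, then the only other ray is a $(-1)$-curve.
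\end{itemize}

Choose a star of $V$ satisfying ($*$) with as few rays as possible, and suppose that two rays meet. If there is a ray as in ($*$), we may take it to be one of the two. For it is nef and big, so if it met no other ray, the others would be disjoint $(-1)$-curves by the Hodge index theorem.

If one of the two rays is a $(-1)$-curve $e$, use Lemma \ref{slide} to glue the other ray to $e$. If not, one of them is a conic and the other has degree at least two. By Corollary \ref{dim} the latter is attached at a general point $x$ of $E$. Slide the point of attachment of the conic along $E$ until it reaches $x$. The limit is a simple map in which the two rays are joined to $E$ through a contracted component.

In both cases, keeping the nodes on $E$ gives a star satisfying ($*$) with fewer rays. This contradiction shows that the rays are disjoint.
\end{proof}

\section{Two Classes on Surfaces of Degree One}\label{small}

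Here $K^2=1$, so that $p\ge11$.

\subsection{The Class $-2K$}

\begin{lem}\label{two}
The variety $V_1(-2K)$ is irreducible. It contains every singular member of $|-2K|$ which misses the base point of $|-K|$.
\end{lem}
\begin{proof}
The members through the base point are not integral. The other singular members are preimages under $\varphi$ of planes tangent to $B$. These planes form an irreducible surface, whose general point gives a curve of genus one by Corollary \ref{dim}.
\end{proof}

\subsection{The Class $-3K$}

\begin{lem}\label{three}
The variety $V_1(-3K)$ is irreducible.
\end{lem}
\begin{proof}
Let $e$ be a $(-1)$-curve. The maps obtained by gluing $e'$ to a general member of $|-K+e|$ form an irreducible family with nodal images. They lie in a unique component $V^e$ of $V_1(-3K)$. It contains $V_0(-3K)$, by the proof of Lemma \ref{drop}.

\medskip
{\bf Step 1.} \emph{A component $V$ having a stratum with pieces $|-K|$ and $V'\subset V_0(-2K)$ is equal to some $V^e$.}

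The total space of the one-parameter family $\tV'$ dominates $X$. Up to finite index, its N\'eron--Severi group is generated by a multisection and the components of the fibres. As $X$ has Picard rank nine, the class of some component of a fibre is not a multiple of $K$. This fibre is of the form $e+e'$. Specialize to it. The anticanonical curve is glued to one of the two components, say $e$, and we keep the node between $e$ and $e'$.

By Lemma \ref{drop} it follows that every component of $V_1(-3K)$ contains $V_0(-3K)$. Since $p_a(-3K)=4$, there are four branches at a general point of $V_0(-3K)$. We must show that they all lie in one component.

\medskip
{\bf Step 2.} \emph{If $R\in|-K|$ is singular, a unique component $V^R$ contains all the curves $C+R$ with $C\in V_1(-2K)$. It is equal to some $V^e$.}

For general $C$, the stable limit over $C+R$ consists of the normalizations $\widetilde C$ and $\widetilde R$, glued at one of the two points $x\in C\cap R$. These maps form an irreducible family, dominated by $R\times B$: the plane defining $C$ is spanned by $\varphi(x)$ and a tangent line to $B$.

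They are also unobstructed. Let $N$ be the normal sheaf modulo torsion. Then $N|_{\widetilde C}(-x)$ has degree two, and $N|_{\widetilde R}$ has degree $0$ or $-1$, according as $R$ has a node or a cusp. Hence $H^1(N)=0$, which proves uniqueness.

The Euler number of the anticanonical pencil is twelve, so it has at least six singular members. Specialize $C$ to $E+R_1$, with $E$ smooth and $R_1\ne R$ singular, and keep the node on $E$. Step 1 now applies.

\medskip
{\bf Step 3.} \emph{Given $e$, choose $R$ disjoint from $e\cap e'$. Then three of the four branches lie in $V^R$, and the remaining one lies in $V^e$.}

Such an $R$ exists because $e\cap e'$ has at most three points, each on a single anticanonical curve. For general $C\in V_0(-K+e)$, the curve $C+e'$ is nodal, as shown in the proof of Proposition \ref{nodal}. Its nodes are the node $z$ of $C$ and four points $y_0,\dots,y_3$ on $e'$. The branches glued at $z$ and one $y_i$ lie in $V^e$. Let $V_{ij}$ be the component containing the branch glued at $y_i$ and $y_j$.

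Specialize $C$ to $R+e$. Then $z$ tends to the singular point of $R$. One of the $y_i$, say $y_0$, tends to $R\cap e'$, and the others tend to points of $e\cap e'$. Let $i,j\ge1$, and let $U$ be a local irreducible component of $V_{ij}$ at $R+e+e'$ containing our branch. Every member of $U$ is singular near the limits of the three unglued nodes.

The persistence of the node $R\cap e$ is one equation, so it defines a locus of dimension at least two in $U$. Along this locus both nodes joining $R$ to $e+e'$ persist. Its members therefore split as the sum of a singular anticanonical curve, necessarily $R$, and a singular member of $|-2K|$ close to $e+e'$. By Lemma \ref{two} the latter fill out $V_1(-2K)$. Hence
\[ V_{12}=V_{13}=V_{23}=V^R .\]

Now list the components containing the four branches along $V_0(-3K)$. Using the branch of $V_0(-3K)$ glued at $y_0$, we get $V^e,V_{01},V_{02},V_{03}$. Using the one glued at $y_i$, with $i\ge1$, we get $V^e,V_{0i},V^R,V^R$. As $V_0(-3K)$ is irreducible, these lists agree up to order. So $V_{0i}=V^R$ for all $i\ge1$, and Step 3 is proved.

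\medskip
Only one component can contain three of the four branches, so the component $V^R$ of Step 3 depends on neither $e$ nor $R$. By Step 2 it equals $V^e$ for some $e$. Applying Step 3 to this $e$, we see that it contains all four branches.
\end{proof}

\section{Conclusion}\label{end}

\subsection{The Irreducibility of $V_g(\beta)$}

\begin{thm}\label{main}
Let $X$ be a del Pezzo surface satisfying {\rm(H)}, let $\beta\in{\rm Pic}(X)$ and let $g\ge1$. Then $V_g(\beta)$ is non-empty if and only if $\beta$ is nef and big and $g\le p_a(\beta)$. In that case it is irreducible of dimension $-K\cdot\beta+g-1$, and its general member is nodal.
\end{thm}
\begin{proof}
The general member of a Severi component misses a general point of $X$. Blowing up and pulling back $\beta$, we may thus assume that $K^2\le7$.

The conditions on $\beta$ and $g$ are necessary by adjunction. If they hold, then $V_g(\beta)$ contains an integral nodal curve of genus $g$: this is clear for $\beta=A_8$, and otherwise we smooth $g$ nodes of the curve given by Proposition \ref{nodal}. In view of Corollary \ref{dim}, only irreducibility remains to be proved.

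We use induction on $d$, and for fixed $\beta$ on $g$. If $g=p_a(\beta)$, then $V_g(\beta)=|\beta|$. The case $g=1$ is covered by Proposition \ref{genusone} and Lemmas \ref{two} and \ref{three}. So let $2\le g<p_a(\beta)$, which implies $d\ge3$, and let $V$ be a component of $V_g(\beta)$.

By Lemma \ref{drop} and induction, $V$ contains $V_{g-1}(\beta)$. By smoothing nodes we see that the latter contains $V_1(\beta)$. Hence $V$ contains a standard curve $E+C'+\sum a_i$, which is nodal. Take a branch of $V$ at this curve, and keep the glued nodes on $E$.

If $C'$ is a union of conics, then $g-1$ of them are glued to $E$ at both intersection points and the others at one. These maps form an irreducible family with nodal images, so $V$ is uniquely determined.

Suppose that $\beta'$ is big. The stratum has as pieces $|-K|$, the $a_i$, and a component $V'$ of some $V_h(\beta')$, glued to $E$ at $s=g-h\ge1$ points. Among the strata of $V$ of this form choose one with $s$ minimal. By induction and Proposition \ref{nodal}, the general member of $V'$ is nodal and $V'$ contains a component of $V_0(\beta')$. By Lemma \ref{mono} all choices of $s$ intersection points occur in the stratum. We claim that $s=1$ or $h=p_a(\beta')$.

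Suppose not. Then the general curve in $V'$ has a node, and the normal bundle of its normalization has degree $d'+2h-2$, where $d'\ge2$ is the degree of $\beta'$. If $d'\ge3$, the sections of this bundle separate the two branches, so the node sweeps out a dense subset of $X$. If $d'=2$, the bundle is free of base points, so the node still moves. In this case $\beta'$ is $A_7$ or $2A_8$, and the node sweeps out the ramification curve of the double cover, which is not contained in an anticanonical curve.

In either case, for general $E$, the nodal curves in $V'$ having a node on $E$ form a non-empty locus of codimension at most one. By Proposition \ref{bound}, its image in the linear system of $\beta'|_E$ also has codimension at most one. So its general member $C$ meets $E$ at one node and at $d'-2$ further distinct points.

Specialize to $C$, taking the two branches of this node among the $s$ points of attachment. The limit is a simple map with one contracted rational component, joined to $E$ and to the two branches. Keeping the nodes on $E$ gives a stratum with invariants $(h+1,s-1)$, contrary to the minimality of $s$.

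Thus $h=\min(g-1,p_a(\beta'))$. The variety $V_h(\beta')$ is irreducible: by induction if $h\ge1$, and because it is a linear system if $h=0$. The stratum is therefore independent of $V$. Its general image is nodal, so it belongs to only one Severi component.
\end{proof}

\begin{cor}
Assume {\rm(H)}, let $\beta$ be nef and big, and let $0\le n<p_a(\beta)$. The integral curves in $|\beta|$ with $n$ nodes and no other singularities form a smooth irreducible variety of codimension $n$. Its closure contains every integral curve in $|\beta|$ of genus at most $p_a(\beta)-n$.
\end{cor}
\begin{proof}
Combine Theorem \ref{main}, Proposition \ref{nodal} and Section \ref{branches}.
\end{proof}

\subsection{An Example in Characteristic Two}

Let $p=2$, and let $X\subset\PP(1,1,2,3)$ be the surface
\[ y^2+a(t)y=x^3+b(t), \]
where $a$ is a cubic with distinct roots $t_1,t_2,t_3$ and $b$ is a general sextic. Writing dots for derivatives, we have $\dot a^2b\ne\dot b^2$ at each $t_i$. So $X$ is a smooth del Pezzo surface of degree one.

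The members of $|-2K|$ missing the base point are the curves $x=q(t)$, with $q=q_0+q_1t+q_2t^2$. Such a curve is singular over $t_i$ exactly when
\[ \dot a^2(q^3+b)=(q_1q^2+\dot b)^2\qquad\text{at }t=t_i .\]
This equation defines a surface $\Delta_i\subset\mathbb A^3$ invariant under translation by $(t-t_i)^2$. A common component of two of the $\Delta_i$ would be invariant under translation by both $1$ and $t^2$, and so would be a plane $q_1={\rm const}$. This is impossible, since the coefficient of $q(t_i)^3$ is not zero.

Only finitely many of these curves are not integral, and the rational ones form a family of dimension one by Corollary \ref{dim}. Hence $V_1(-2K)$ has at least three irreducible components.

\end{document}
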